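\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mthm}{Theorem}
\newtheorem{mprop}[mthm]{Proposition}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\I}{\mathbb I}
\newcommand{\Ib}{\mathbb I_\bullet}
\newcommand{\Iw}{\mathbb I_\circ}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\T}{\mathbb T}
\newcommand{\sqq}{\mathbf v}
\newcommand{\ch}{\mathcal H}
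\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cn}{\mathcal N}
\newcommand{\cm}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cz}{\mathcal Z}
\newcommand{\G}{\mathsf G}
\newcommand{\Fo}{\mathsf F}
\newcommand{\U}{\mathbf U}
\newcommand{\bA}{\mathbf A}
\newcommand{\tU}{\widetilde{\mathbf U}}
\newcommand{\tUi}{\widetilde{\mathbf U}^\imath}
\newcommand{\iH}{\widetilde{\mathcal H}^\imath}
\newcommand{\tE}{\widetilde E}
\newcommand{\tpsi}{\widetilde\psi}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\triangleright}
\newcommand{\tl}{\triangleleft}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rep}{rep}
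\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Hall algebras and quantum symmetric pairs for arbitrary Satake diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an $\imath$Hall algebra to every Satake diagram of symmetrizable Kac--Moody type and embed the universal $\imath$quantum group in it, the generators $B_i$ going to the simple modules. In finite type the embedding is an isomorphism. Earlier Hall algebra realizations required a symmetric Cartan matrix, even Cartan integers $c_{i,\tau i}$, and no black nodes. The multiplication is defined from the derived Hall algebra of a valued quiver, using an automorphism built from reflection functors and Fourier transforms. For every quasi-split diagram, type $A_{2r}$ included, the new algebra is a localized quotient of an ordinary Ringel--Hall algebra by relations weighted with an additive character. For a quiver with involution it is the algebra of Lu and Wang.
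\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

\subsubsection{Hall algebras and quantum groups}
By theorems of Ringel \cite{Ri} and Green \cite{Gr}, the simple representations of a valued quiver over $\F_q$ generate in the Hall algebra one half of a quantum group, at the parameter $\sqq=\sqrt q$. Bridgeland \cite{Br} obtained the Drinfeld double $\tU$ from $2$-periodic complexes.

\subsubsection{$\imath$Quantum groups}
The quantum symmetric pairs of Letzter \cite{Le} and Kolb \cite{Ko} are indexed by Satake diagrams $(\I=\Iw\sqcup\Ib,\tau)$. Their coideal subalgebras are central reductions of the universal $\imath$quantum groups $\tUi\subset\tU$ of \cite{LW1,WZ}. The main theorem of Lu and Wang \cite[Theorem G]{LW1} identifies $\tUi$ with a twisted semi-derived Hall algebra when the diagram comes from a simply-laced Dynkin quiver with an involution. In \cite{LW2} they extended this to an embedding in Kac--Moody type. To our knowledge, \cite{LW2} covers the largest class of diagrams treated by Hall algebras so far. It has three hypotheses:
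\begin{enumerate}
\item[(a)] the Cartan matrix $(c_{ij})$ is symmetric;
\item[(b)] every $c_{i,\tau i}$ is even;
\item[(c)] the diagram is quasi-split, that is, $\Ib=\emptyset$.
\end{enumerate}
Condition (b) excludes the non-split quasi-split diagram of type $A_{2r}$ and its affine analogue; cf.\ \cite{LWZ}. The removal of (a) and (c) is proposed in \cite[\S1.5]{LW1}.

\subsection{Goal}
We remove all three hypotheses. The construction in \cite{LW1} is governed by the orbit category of $D^b(Q)$ under an auto-equivalence inducing $-\tau$ on the root lattice. For a general diagram the involution to be lifted is $\theta=-w_\bullet\tau$, and there is usually no lift.

\begin{mprop}[Proposition~\ref{prop:nogo}]
Let $Q$ be acyclic. If $\theta$ is induced by a triangle auto-equivalence of $D^b(Q)$, then no white vertex $i$ is adjacent to $\tau i$ or to a black vertex.
\end{mprop}

However, $\theta$ always lifts to an automorphism $\G$ of the \emph{derived Hall algebra} of $Q$, because there a Fourier transform can reverse any arrow. We use $\G$ to define the Hall algebra that the missing orbit category would have.

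\subsection{An overview of the results}
Let $Q$ be an acyclic valued quiver for the given Cartan matrix; $\tau$ need not preserve its orientation. The \emph{$\imath$Hall algebra} $\iH$ is free over a Laurent polynomial ring $\T$. Its basis consists of the isoclasses of complexes $Y=\Sigma^{-1}N\oplus M$, where $M,N\in\rep Q$ and $N$ is supported on $\Ib$. The multiplication is
\begin{equation}\label{eq:intro}
[X]*[Y]=\sum_{Z\subseteq M}\sqq^{-\frac12(\theta Z,Z)-\la Z,Y\ra}\;\pr\Big([X]\,\K_Z\,\G[Z]\,[Y/Z]\Big).
\end{equation}
Here $Z$ runs over the subrepresentations of $M$, $\K_Z\in\T$, and the product on the right is the derived Hall product. The map $\pr$ discards the complexes that are not of the above shape. The structure constants are thus counts of triangles, weighted by character sums.

\begin{mthm}[Theorem~\ref{thm:assoc}]
The multiplication \eqref{eq:intro} is associative.
\end{mthm}

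\begin{mthm}[Theorem~\ref{thm:main}]\label{thm:C}
For every generalized Satake diagram of symmetrizable Kac--Moody type there is an injective algebra homomorphism
\[
\tpsi:\tUi_{|v=\sqq}\longrightarrow\iH,\qquad B_i\mapsto[S_i].
\]
In finite type, $\tpsi$ is an isomorphism.
\end{mthm}

In the quasi-split case $\iH$ comes from an abelian category. Let $\ce$ be the category of representations of $Q$ equipped with maps $\ep:V_i\to V_{\tau i}$ such that $\ep^2=0$. We require $\ep$ to commute with those arrows whose direction is respected by $\tau$, and impose nothing on the others.

\begin{mthm}[Theorem~\ref{thm:qs}, Corollary~\ref{cor:LW}]\label{thm:D}
If $\Ib=\emptyset$, then $\iH$ is a localization of the quotient of the twisted Ringel--Hall algebra of $\ce$ by the relations {\rm(R1)--(R3)} of \S\ref{subsec:E}. If moreover $Q$ is an unvalued quiver preserved by $\tau$, then $\iH$ is the $\imath$Hall algebra of \cite{LW1}.
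\end{mthm}

\subsection{Related work}
Fourier transforms of Hall algebras go back to Lusztig. Sevenhant and Van den Bergh \cite{SV1} combined them with reflection functors to obtain Lusztig's symmetries. On the composition subalgebra of the derived Hall algebra, $\G$ is a Hall-theoretic counterpart of a product of the braid symmetries of \cite{KKOP}. Formula \eqref{eq:intro} is modelled on the $\Delta$-Hall algebras of \cite{CLR} and the periodic derived Hall algebras of \cite{Zh}, where the role of $\G$ is played by a shift. There are also purely algebraic descriptions of $\imath$quantum groups by deformed products: the star products of Kolb and Yakimov \cite{KY1,KY2} and, for all quasi-split diagrams, the $\imath$Hopf algebras of \cite{CLPRW}. Our proof of injectivity adapts the coideal argument of Letzter and Kolb \cite[\S\S5--6]{Ko}. No presentation of $\tUi$ is used.

\subsection{Future works}
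When $\Ib\ne\emptyset$, the algebra $\iH$ is defined by the counting formula \eqref{eq:intro}. We do not know whether it has a description by an exact category as in Theorem~\ref{thm:D}. We also work throughout at $v=\sqq$ and do not discuss generic forms.

\subsection{Organization}
Section~\ref{sec:DH} collects what we need about derived Hall algebras. The algebra $\iH$ is constructed in Section~\ref{sec:iH} and compared with $\tUi$ in Section~\ref{sec:iQG}. Section~\ref{sec:qs} treats quasi-split diagrams.

\subsection{Notations}
Hall algebras and quantum groups are taken over $\C$. We fix a prime power $q$ and a nontrivial character $\chi:\F_q\to\C^\times$.

$\triangleright$ $(c_{ij})_{i,j\in\I}$ is a symmetrizable generalized Cartan matrix, and $(\alpha_i,\alpha_j)=d_ic_{ij}$ is the symmetric form on $\Z\I$, with integers $d_i\geq1$.

$\triangleright$ $\sqq=\sqrt q$ and $\sqq_i=\sqq^{d_i}$.

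$\triangleright$ $|z|\in\Z\I$ is the degree of a homogeneous element $z$.

$\triangleright$ An object used as an argument of a form, or as an index, stands for its class in $\Z\I$.

\section{Derived Hall algebras and Fourier transforms}\label{sec:DH}

In this section we express the derived Hall algebra in terms that do not involve the orientation, and deduce that Fourier transforms act on it.

\subsection{Valued quivers}
Join $i\neq j$ by $-(\alpha_i,\alpha_j)/\lcm(d_i,d_j)$ edges $h$, each with valuation $d_h=\lcm(d_i,d_j)$. A \emph{quiver} $Q$ will mean an acyclic orientation of this graph. Put $\F_i=\F_{q^{d_i}}$ and $\F_h=\F_{q^{d_h}}$ inside $\overline{\F}_q$. For families $V=(V_i)$ and $V'=(V_i')$ of finite-dimensional $\F_i$-spaces, set
\[
\mathbf E(V,V')=\bigoplus_{h:i\to j}\Hom_{\F_h}(\F_h\otimes_{\F_i}V_i,\ \F_h\otimes_{\F_j}V'_j).
\]
Extensions of scalars will be suppressed, and $\Tr$ denotes the $\F_h$-linear trace followed by $\Tr_{\F_h/\F_q}$. A representation is a pair $(V,x)$ with $x\in\mathbf E(V,V)$. This is the usual hereditary category $\rep Q$ of a species \cite{DR}, with simple objects $S_i$. Its Euler form over $\F_q$ is
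\[
\la\alpha,\beta\ra=\alpha\cdot\beta-e(\alpha,\beta),\qquad
\alpha\cdot\beta=\sum_id_i\alpha(i)\beta(i),\qquad e(\alpha,\beta)=\sum_{h:i\to j}d_h\alpha(i)\beta(j),
\]
where $\alpha(i)$ is the coefficient of $\alpha_i$ in $\alpha$. Its symmetrization is $(\cdot,\cdot)$.

\subsection{Ringel--Hall algebras}
The Hall algebra $\ch=\ch(Q)$ has the isoclasses of representations as a basis, and
\begin{equation}\label{eq:hall}
[M][N]=\sqq^{\la M,N\ra}\sum_{[L]}\frac{|\Ext^1(M,N)_L|}{|\Hom(M,N)|}[L]
=\sqq^{-M\cdot N-e(M,N)}\sum_{y\in\mathbf E(M,N)}\begin{bmatrix}x_N&y\\0&x_M\end{bmatrix}.
\end{equation}
Let $\ch^+$ be the span of the nonzero representations, and $\cc$ the subalgebra generated by the $[S_i]$.

\begin{theorem}[\cite{Ri,Gr}; for the specialized parameter see \cite{SV2,DX}]\label{thm:RG}
The quantum Serre relations at $v=\sqq$ are defining relations for $\cc$. In finite type, $\cc=\ch$.
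\end{theorem}

Define a bilinear form by $([M]\,|\,[N])=\delta_{[M],[N]}|\Aut M|$, and bilinear operations by
\[
[Z]\tr[M]=\sqq^{-\la Z,M\ra}\sum_{f:Z\hookrightarrow M}[\Coker f],\qquad
[M]\tl[Z]=\sqq^{-\la M,Z\ra}\sum_{f:M\twoheadrightarrow Z}[\Ker f].
\]
By Riedtmann's formula, $([M][N]\,|\,[L])$ is $\sqq^{\la M,N\ra}$ times the number of short exact sequences $N\hookrightarrow L\twoheadrightarrow M$. Hence, for homogeneous $a,b,c$,
\begin{equation}\label{eq:adj}
(a\tr b\,|\,c)=\sqq^{-\frac12(|a|,|a|)-(|a|,|c|)}(b\,|\,ca),\qquad
(b\tl a\,|\,c)=\sqq^{-\frac12(|a|,|a|)-(|a|,|c|)}(b\,|\,ac).
\end{equation}
In particular $\tr$ is a left action of $\ch$.

Call a homogeneous $p\in\ch^+$ \emph{primitive} if $(p\,|\,\ch^+\ch^+)=0$. The form is positive definite on the real span of the basis, so the primitive elements generate $\ch$.

\subsection{Derived Hall algebras}
The twisted derived Hall algebra $\cd=\cd(Q)$ has the isoclasses of $D^b(Q)$ as a basis. Its multiplication
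\[
[X][Y]=\sqq^{\la X,Y\ra}\prod_{i\ge0}|\Hom(X,\Sigma^{-i}Y)|^{(-1)^{i+1}}\sum_{f:X\to\Sigma Y}[\Sigma^{-1}\cone f]
\]
is associative \cite{To,XX}; we use the dual normalization of \cite{XX}. The algebra is graded by $K_0=\Z\I$. We give it the positive definite Hermitian form for which the basis is orthogonal and
\[
\|[X]\|^2=|\Aut X|\prod_{i>0}|\Hom(X,\Sigma^{-i}X)|^{(-1)^i}.
\]
An $\F_q$-linear triangle equivalence induces a unitary isomorphism of derived Hall algebras.

For $a\in\ch$ we write $a^{[n]}\in\cd$ for its $n$-th shift, and we identify $a$ with $a^{[0]}$. Let $\cd_{\le n}$ (respectively, $\cd_{\ge n}$) be the subalgebra spanned by the direct sums of objects $\Sigma^mM$, $M\in\rep Q$, with $m\le n$ (respectively, $m\ge n$). We extend $\tr$ to an action of $\ch$ on $\cd_{\le0}$ by
\[
a\tr(z\,b)=\sqq^{-(|a|,|z|)}z\,(a\tr b)\qquad(z\in\cd_{\le-1},\ b\in\ch).
\]

\begin{lemma}\label{lem:rel}
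{\rm(1)} Multiplication in increasing order of $n$ is an isometry from the restricted tensor product $\bigotimes_n\ch^{[n]}$ onto $\cd$. It takes tensors of basis elements to multiples of basis elements.

{\rm(2)} For $z\in\cd_{\ge n+2}$ and $z'\in\cd_{\le n}$ we have $zz'=\sqq^{(|z|,|z'|)}z'z$.

{\rm(3)} For $a,b\in\ch$ we have
\[
a^{[n+1]}b^{[n]}=\sum_{[Z]}\frac{\sqq^{\frac12(Z,Z)-(|a|-Z,\,|b|-Z)}}{|\Aut Z|}\,([Z]\tr b)^{[n]}(a\tl[Z])^{[n+1]}.
\]

{\rm(4)} Let $p$ be primitive of degree $\gamma$. For $z\in\cd_{\le0}$, $a\in\ch$ and $z'\in\cd_{\ge1}$,
\begin{align}
p^{[1]}z-\sqq^{-(\gamma,|z|)}z\,p^{[1]}&=p\tr z,\label{eq:p1}\\
az'p^{[-1]}-\sqq^{-(\gamma,|a|+|z'|)}p^{[-1]}az'&=\sqq^{-(\gamma,|z'|)}(a\tl p)\,z'.\label{eq:p2}
\end{align}
\end{lemma}

\begin{proof}
Let $[X]\in\cd_{\le n}$ and $[Y]\in\cd_{\ge n+1}$. Then $\Hom(X,\Sigma^iY)=0$ for $i>0$, and $\Hom(Y,\Sigma^iX)=0$ for $i\le0$. Hence
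\begin{equation}\label{eq:split}
[X][Y]=\sqq^{-\la X,Y\ra}[X\oplus Y],\qquad \|[X\oplus Y]\|^2=q^{\la X,Y\ra}\|[X]\|^2\|[Y]\|^2,
\end{equation}
which gives (1). If $[Y]\in\cd_{\ge n+2}$, then also $[Y][X]=\sqq^{\la Y,X\ra}[X\oplus Y]$. This gives (2).

For representations $M,N$ we have $[\Sigma M][N]=\sqq^{-\la M,N\ra}\sum_{f:M\to N}[\Coker f\oplus\Sigma\Ker f]$. Factor $f$ through its image $Z$, and put $K=\Ker f$ and $C=\Coker f$. Then (3) follows from \eqref{eq:split} and
\[
-\la M,N\ra-\la C,K\ra+\la M,Z\ra+\la Z,N\ra=\tfrac12(Z,Z)-(K,C).
\]
If one factor in (3) is primitive of degree $\gamma$, then by \eqref{eq:adj} only $Z=0$ and the $Z$ of class $\gamma$ contribute. Together with (2), this gives (4).
\end{proof}

In particular,
\begin{equation}\label{eq:SS}
S_k^{[n+1]}S_l^{[n]}=\sqq^{-(\alpha_k,\alpha_l)}S_l^{[n]}S_k^{[n+1]}+\delta_{kl}(\sqq_k-\sqq_k^{-1}).
\end{equation}

\subsection{Fourier transforms}
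Let the quiver $Q'$ be obtained from $Q$ by reversing a set $\Omega_1$ of arrows, and let $e_1$ be the part of $e$ contributed by $\Omega_1$. For $(V,x)$ of class $\alpha$, put
\begin{equation}\label{eq:Fourier}
\Fo_\chi[V,x]=\sqq^{-e_1(\alpha,\alpha)}\sum_{z}\chi\Big(\sum_{h\in\Omega_1}\Tr x_hz_h\Big)\big[V,(x_h)_{h\notin\Omega_1},z\big]\in\ch(Q'),
\end{equation}
where $z$ runs over all families of maps along the reversed arrows.

\begin{lemma}[cf.\ \cite{SV1}]\label{lem:Fourier}
The map $\Fo_\chi$ is an algebra isomorphism, and $(\Fo_\chi a\,|\,\Fo_{\bar\chi}b)=(a\,|\,b)$. Applying $\Fo_\chi$ to $\ch^{[n]}$ for odd $n$, and $\Fo_{\bar\chi}$ for even $n$, defines a unitary graded algebra isomorphism $\Fo:\cd(Q)\to\cd(Q')$ which fixes every $S_i^{[n]}$.
\end{lemma}

\begin{proof}
Apply $\Fo_\chi$ to \eqref{eq:hall}, with $M,N$ of classes $\alpha,\beta$. The sum over the $y_h$ with $h\in\Omega_1$ vanishes unless $z$ preserves the underlying space of $N$, and then it gives $q^{e_1(\alpha,\beta)}$. Multiplicativity now follows from
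\[
-e(\alpha,\beta)+2e_1(\alpha,\beta)-e_1(\alpha+\beta,\alpha+\beta)=-e_{Q'}(\alpha,\beta)-e_1(\alpha,\alpha)-e_1(\beta,\beta).
\]
Since $([V,x]\,|\,[V,x'])$ counts the $g\in\prod GL(V_i)$ with $gx=x'$, orthogonality of characters gives the identity for the forms. Thus $\Fo_\chi$ is unitary, and it is bijective by symmetry between $Q$ and $Q'$.

By \eqref{eq:adj} we get $\Fo_\chi(a\tr b)=\Fo_{\bar\chi}a\tr\Fo_\chi b$, and likewise for $\tl$. Moreover $\Fo_{\bar\chi}\otimes\Fo_\chi$ preserves the canonical element $\sum|\Aut Z|^{-1}[Z]\otimes[Z]$ in each degree. So $\Fo$ respects Lemma~\ref{lem:rel}(2)--(3), and these relations determine the multiplication of $\cd$.
\end{proof}

\section{Hall algebras for Satake diagrams}\label{sec:iH}

In this section we construct the automorphism $\G$ and the algebra $\iH$.

\subsection{Satake diagrams}
Let $\Ib\subseteq\I$ be of finite type, with longest Weyl group element $w_\bullet$, and put $\Iw=\I\setminus\Ib$. Vertices in $\Ib$ are \emph{black} and those in $\Iw$ are \emph{white}. Let $\tau$ be an involution of $\I$ preserving $(\cdot,\cdot)$, possibly the identity. Following \cite{RV}, we call $(\Ib,\tau)$ a \emph{generalized Satake diagram} if
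\begin{enumerate}
\item[(S1)] $\tau\Ib=\Ib$, and $w_\bullet\alpha_j=-\alpha_{\tau j}$ for $j\in\Ib$;
\item[(S2)] there are no $i=\tau i\in\Iw$ and $j\in\Ib$ with $c_{ij}=-1$ and $w_\bullet\alpha_i=\alpha_i+\alpha_j$.
\end{enumerate}
Every Satake diagram (admissible pair in \cite{Ko}) is of this kind, since a pair violating (S2) has $\alpha_i(\rho_\bullet^\vee)=-\frac12\notin\Z$. We fix such a diagram, and a lift of $\tau$ to an involution of the set of edges.

The map $\theta=-w_\bullet\tau$ is an isometric involution of $\Z\I$ which fixes $\Z\Ib$ pointwise. For $i\in\Iw$ put $\nu_i=w_\bullet\alpha_i-\alpha_i\in\N\Ib$. Then $\nu_{\tau i}=-w_\bullet\nu_i=\nu_i$, so
\begin{equation}\label{eq:beta}
\beta_i:=(1-\theta)\alpha_i=\alpha_i+\alpha_{\tau i}+\nu_i=\beta_{\tau i}.
\end{equation}
For $j\in\Ib$ we have $(\nu_i,\alpha_j)=-(\alpha_i,\alpha_j+\alpha_{\tau j})$. Hence every black neighbour of $i$ lies in the support of $\nu_i$.

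\begin{proposition}\label{prop:nogo}
Suppose that $\theta$ preserves the Euler form of a quiver $Q$, as it does if it is induced by a triangle auto-equivalence of $D^b(Q)$. Then no white vertex $i$ is adjacent to $\tau i$ or to a black vertex.
\end{proposition}

\begin{proof}
Since $\theta\beta_i=-\beta_i$, we have $\la\beta_i,\mu\ra=0=\la\mu,\beta_i\ra$ whenever $\theta\mu=\mu$. This applies to $\mu=\alpha_j$ for $j\in\Ib$, and to $\mu=\alpha_i-\alpha_{\tau i}$.

Suppose the full subquiver on the support of $\beta_i$ has an arrow. Then it has a source $a$ and a sink $b\neq a$ joined by a path. We have $\la\beta_i,\alpha_a\ra>0$ and $\la\alpha_b,\beta_i\ra>0$, so $a$ and $b$ are white. Hence $\{a,b\}=\{i,\tau i\}$. But then $\la\beta_i,\alpha_a\ra=d_i>\la\beta_i,\alpha_b\ra$, a contradiction.
\end{proof}

\subsection{The automorphism $\G$}
From now on $Q$ is any quiver in which the edges between $\Ib$ and $\Iw$ point from black to white. Let $Q_\bullet$ be its full subquiver on $\Ib$, and $\ch_\bullet=\ch(Q_\bullet)\subseteq\ch$.

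We recall two facts about reflection functors \cite{DR,Ha}. First, let $j$ be a source of a quiver $Q'$. There is a triangle equivalence $R_j:D^b(s_jQ')\to D^b(Q')$ inducing $s_j$ on $\Z\I$. It sends $S_j$ to $\Sigma^{-1}S_j$, and it matches the other indecomposable representations of the two quivers bijectively. By \eqref{eq:split},
\begin{equation}\label{eq:R}
R_j(\cd_{\le n})\subseteq\cd_{\le n},\qquad R_j(\cd_{\ge n})=\C\big[S_j^{[n-1]}\big]\,\cd_{\ge n}.
\end{equation}
Second, there is a reduced expression $w_\bullet=s_{j_1}\cdots s_{j_\ell}$ in which each $j_r$ is a source of $s_{j_{r-1}}\cdots s_{j_1}Q_\bullet$. The objects $M_r=R_{j_1}\cdots R_{j_{r-1}}(S_{j_r})$ are then the indecomposable representations of $Q_\bullet$, and $\Ext^1(M_s,M_r)=0$ for $s\ge r$.

Let $Q^{(r)}$ be obtained from $Q$ by replacing $Q_\bullet$ with $s_{j_r}\cdots s_{j_1}Q_\bullet$. Then $j_r$ is a source of $Q^{(r-1)}$, and $s_{j_r}Q^{(r-1)}$ differs from $Q^{(r)}$ only in the edges from $j_r$ to white vertices. Put $\mathsf T_r=R_{j_r}\Fo:\cd(Q^{(r)})\to\cd(Q^{(r-1)})$. The involution $\tau$ gives an equivalence $\rep Q\to\rep\tau Q$. We define $\G$ to be the composition
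\[
\G:\ \cd(Q)\xrightarrow{\ \tau\Sigma^{-1}\ }\cd(\tau Q)\xrightarrow{\ \Fo\ }\cd(Q^{(\ell)})\xrightarrow{\ \mathsf T_1\cdots\mathsf T_\ell\ }\cd(Q).
\]

\begin{proposition}\label{prop:G}
The map $\G$ is a unitary algebra automorphism with $|\G z|=\theta|z|$. For $n\in\Z$ and $j\in\Ib$,
\[
\G(\cd_{\le n})\subseteq\cd_{\le n-1},\qquad \G(\cd_{\ge n})=\ch_\bullet^{[n-2]}\,\cd_{\ge n-1},\qquad \G(S_j^{[n]})=S_j^{[n-2]}.
\]
\end{proposition}

\begin{proof}
The first sentence and the first formula follow from Lemma~\ref{lem:Fourier} and \eqref{eq:R}. The Fourier transform in $\mathsf T_r$ fixes the objects supported on $\Ib$, so on these $\mathsf T_r$ is the reflection functor of the black subquiver. Iterating \eqref{eq:R} gives
\[
\G(\cd_{\ge n})=\C\big[M_\ell^{[n-2]}\big]\cdots\C\big[M_1^{[n-2]}\big]\,\cd_{\ge n-1}.
\]
As $\Ext^1(M_s,M_r)=0$ for $s\ge r$, these ordered monomials span $\ch_\bullet^{[n-2]}$.

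Finally, $\G(S_j^{[n]})$ is the isoclass of an indecomposable object of class $(-1)^n\alpha_j$. So it is $S_j^{[m]}$ with $m\equiv n\pmod 2$, and the first two formulas give $n-2\le m\le n-1$.
\end{proof}

Put
\[
\cn=\ch_\bullet^{[-1]}\,\ch,\qquad\cm=\G(\ch)\,\cn.
\]
The space $\cn$ has the basis $[\Sigma^{-1}N\oplus M]$, with $M\in\rep Q$ and $N\in\rep Q_\bullet$. Let $\pr:\cd\to\cn$ be the orthogonal projection. It fixes these basis elements and kills all others.

\begin{lemma}\label{lem:M}
We have $\cm=\cd_{\le0}\cap\G(\cd_{\ge0})$, so $\cm$ is a subalgebra. Multiplication $\G(\ch)\otimes\cn\to\cm$ is bijective. The kernel of $\pr|_{\cm}$ is the right ideal $\G(\ch^+)\cn$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:G}, $\G(\cd_{\ge1})=\cn\otimes\cd_{\ge1}$. Hence $\G(\cd_{\ge0})=\G(\ch)\otimes\cn\otimes\cd_{\ge1}$. Since $\cm\subseteq\cd_{\le0}$ and $\cd=\cd_{\le0}\otimes\cd_{\ge1}$, the first two claims follow. The spaces $\ch^+\cd_{\ge1}$ and $\cd_{\ge1}$ are orthogonal. Applying $\G$, we see that $\G(\ch^+)\cn$ is orthogonal to $\cn$. It equals $\G(\ch^+)\cm$, so it is a right ideal.
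\end{proof}

The next lemma identifies $\G$ on the white simple objects.

\begin{lemma}\label{lem:u}
Let $i\in\Iw$, and let $0\ne u\in\ch$ have degree $-\theta\alpha_i$. If $[S_j]\tr u=0$ for all $j\in\Ib$, then $\G[S_i]\in\C^\times u^{[-1]}$.
\end{lemma}

\begin{proof}
Since $\cd_{\ge-1}\subseteq\G(\cd_{\ge0})$, we have $u^{[-1]}\in\cm\cap\cd_{\le-1}=\G(\ch)\ch_\bullet^{[-1]}$. Write $u^{[-1]}=u'+u''$, with $u'\in\G(\ch)$ and $u''\in\G(\ch)(\ch_\bullet^+)^{[-1]}$.

The simple objects generate $\ch_\bullet$. Therefore $(\ch^+_\bullet)^{[-1]}=\G\big((\ch^+_\bullet)^{[1]}\big)$, and $u''$ is orthogonal to $u'$. Also $u''\in\sum_{j\in\Ib}\cd_{\le-2}\,(\ch[S_j])^{[-1]}$, so $u''$ is orthogonal to $u^{[-1]}$ by \eqref{eq:adj}. Hence $u''=0$. Thus $u^{[-1]}=\G(a)$, where $a\in\ch$ has degree $\alpha_i$.
\end{proof}

\subsection{The $\imath$Hall algebra}
Let $\T$ be the Laurent polynomial algebra in $\K_i$ $(i\in\I)$ and $\LL_j$ $(j\in\Ib)$, and write $\K_\gamma=\prod\K_i^{\gamma(i)}$. Give each monomial $g$ a weight, additively, by
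\[
\wt\K_\gamma=\gamma+\theta\gamma,\qquad\wt\LL_j=-\alpha_j.
\]
All these weights are fixed by $\theta$. Let $\T\cd$ be the smash product in which $gz=\sqq^{(\wt g,|z|)}zg$. We extend $\pr$ left $\T$-linearly, and define a left $\T$-linear map $\Phi:\T\cn\to\T\cm$ by
\begin{equation}\label{eq:Phi}
\Phi(y)=\sum_{[Z]}\frac{\sqq^{-\frac12(\theta Z,Z)}}{|\Aut Z|}\,\K_Z\,\G[Z]\,([Z]\tr y)\qquad(y\in\cn).
\end{equation}
The sum is finite, and $\pr\Phi(y)=y$ by Lemma~\ref{lem:M}.

\begin{definition}
The \emph{$\imath$Hall algebra} $\iH$ of $(Q,\Ib,\tau)$ is the space $\T\cn$ with the multiplication
\[
x*y=\pr\big(x\,\Phi(y)\big).
\]
\end{definition}

Let $Y=\Sigma^{-1}N\oplus M$. By \eqref{eq:split}, $[Z]\tr[Y]$ is $\sqq^{-\la Z,Y\ra}$ times the sum of the cones of the monomorphisms $Z\to M\subseteq Y$. So this multiplication is the one in \eqref{eq:intro}. We record that $\Phi$ is the identity on $\T\ch_\bullet^{[-1]}$, and that
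\begin{equation}\label{eq:PhiS}
\Phi[S_k]=[S_k]+\sqq^{-\frac12(\theta\alpha_k,\alpha_k)-d_k}\,\K_k\,\G[S_k]\qquad(k\in\I).
\end{equation}

\begin{theorem}\label{thm:assoc}
We have $\Phi(x*y)=\Phi(x)\Phi(y)$. Consequently $\iH$ is an associative algebra with unit $[0]$, and $\Phi$ embeds it in $\T\cd$.
\end{theorem}

\begin{proof}
We show that the image of $\Phi$ is the common kernel of a family of twisted derivations. For a primitive element $p$ of degree $\gamma$, put
\[
\xi_p=\G(p^{[-1]})+c_\gamma\,p^{[1]}\K_\gamma,\qquad c_\gamma=\sqq^{-\frac12(\theta\gamma,\gamma)-\frac32(\gamma,\gamma)}.
\]
Let $\sigma_\gamma$ be the automorphism $gz\mapsto\sqq^{-(\theta\gamma,\wt g+|z|)}gz$ of $\T\cd$, and set $D_p(z)=z\xi_p-\xi_p\sigma_\gamma(z)$. Then $D_p(zz')=zD_p(z')+D_p(z)\sigma_\gamma(z')$ and $D_p(\T)=0$. Hence
\[
\cz=\{z\in\T\cm\mid D_p(z)=0\text{ for all primitive }p\}
\]
is a subalgebra containing $\T$.

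\emph{Step 1.} We claim that for $a\in\ch$ of degree $\alpha$ and homogeneous $y\in\cn$,
\begin{equation}\label{eq:D}
D_p\big(\G(a)y\big)=\sqq^{-(\theta\gamma,|y|)}\Big(\G(a\tl p)\,y-c_\gamma\,\sqq^{-(\gamma+\theta\gamma,\,\alpha-\gamma)}\,\K_\gamma\,\G(a)\,(p\tr y)\Big).
\end{equation}
Since $y\in\G(\cd_{\ge1})$, applying $\G$ to \eqref{eq:p2} shows that $\G(p^{[-1]})$ contributes the first term. Put $z=\G(a)y\in\cd_{\le0}$. By \eqref{eq:p1}, the element $p^{[1]}\K_\gamma$ contributes
\[
\big(zp^{[1]}-\sqq^{(\gamma,|z|)}p^{[1]}z\big)\K_\gamma=-\sqq^{(\gamma,|z|)}(p\tr z)\K_\gamma=-\sqq^{(\gamma,|y|)}\G(a)(p\tr y)\K_\gamma.
\]
The last equality uses $\G(a)\in\cd_{\le-1}$. Moving $\K_\gamma$ to the left gives the second term.

\emph{Step 2: $\Phi(\T\cn)\subseteq\cz$.} Let $y\in\cn$ be homogeneous, and let $\Phi_\alpha$ be the part of \eqref{eq:Phi} in which $Z$ has class $\alpha$. By \eqref{eq:adj},
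\[
\sum_{[L]\text{ of class }\alpha+\gamma}\frac{([L]\tl p)\otimes[L]}{|\Aut L|}=\sqq^{-\frac12(\gamma,\gamma)-(\gamma,\alpha)}\sum_{[Z]\text{ of class }\alpha}\frac{[Z]\otimes p[Z]}{|\Aut Z|}.
\]
So the first term of \eqref{eq:D}, evaluated on $\Phi_{\alpha+\gamma}$, is
\[
\sqq^{-\frac12(\theta\alpha,\alpha)-(\theta\gamma,|y|)-(\gamma,\alpha)+\frac12(\theta\gamma-\gamma,\gamma)}\;\K_{\alpha+\gamma}\sum_{[Z]\text{ of class }\alpha}\frac{\G[Z]\,\big((p[Z])\tr y\big)}{|\Aut Z|}.
\]
The second term of \eqref{eq:D}, evaluated on $\Phi_\alpha$, is the negative of this. Hence $D_p\Phi(y)=0$.

\emph{Step 3: $\pr$ is injective on $\cz$.} Let $0\ne z\in\cz$ with $\pr z=0$. By Lemma~\ref{lem:M} we can write $z=\sum g\,\G(a_{g,y})\,y$, where $g$ runs over the monomials, $y$ runs over the basis of $\cn$, and $a_{g,y}\in\ch^+$. Let $\alpha$ be of minimal height among the degrees occurring in the $a_{g,y}$, and let $a\neq0$ be the degree $\alpha$ component of one of them.

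In $D_p(z)$, consider the terms whose factor in $\G(\ch)$ comes from degree $\alpha-\gamma$. By minimality only the first term of \eqref{eq:D} contributes to them, so $a\tl p=0$. This holds for all primitive $p$. By \eqref{eq:adj}, $a$ is orthogonal to $\sum_pp\ch=\ch^+$, which is absurd.

\emph{Step 4.} Both $\Phi(x)\Phi(y)$ and $\Phi(x*y)$ lie in $\cz$. The element $\Phi(x)-x$ lies in the kernel of $\pr$ on $\T\cm$, which is a right ideal. So both have projection $x*y$, and they are equal by Step 3.
\end{proof}

\begin{example}
For type AII$_3$, take $Q=(1\to2\leftarrow3)$, $\Ib=\{1,3\}$ and $\tau=\mathrm{Id}$. Then $\G[S_2]=[\Sigma^{-1}I_2]$, where $I_2$ is the injective hull of $S_2$, and
\[
[S_2]*[S_2]=\sqq^{-1}[S_2\oplus S_2]+\sqq^{-4}(q-1)\,\K_2\,[\Sigma^{-1}(S_1\oplus S_3)].
\]
\end{example}

\section{$\imath$Hall algebras and $\imath$quantum groups}\label{sec:iQG}

In this section we prove Theorem~\ref{thm:C}. All quantum algebras are taken at $v=\sqq$.

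\subsection{The $\imath$quantum group $\tUi$}
The algebra $\tU$ is generated by $E_i,F_i$ and commuting invertible elements $K_i,K_i'$ $(i\in\I)$. The $E_i$ and the $F_i$ satisfy the quantum Serre relations, and
\[
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i'}{\sqq_i-\sqq_i^{-1}},\qquad K_iz=\sqq^{(\alpha_i,|z|)}zK_i,\qquad K_i'z=\sqq^{-(\alpha_i,|z|)}zK_i',
\]
where $|E_j|=\alpha_j=-|F_j|$. The $K_i,K'_i$ are group-like, and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad\Delta(F_i)=F_i\otimes K_i'+1\otimes F_i.
\]
We write $K_\mu$ and $K'_\mu$ for the monomials attached to $\mu\in\Z\I$. There is a triangular decomposition $\tU=\U^+\otimes\tU^0\otimes\U^-$, and Theorem~\ref{thm:RG} identifies $\U^+$ with $\cc$.

For $i\in\Iw$ let $u_i=T''_{w_\bullet,1}(E_{\tau i})$, in Lusztig's notation. By \cite[38.1.6, 40.1.2]{Lu}, $u_i$ is a nonzero element of $\U^+$ of degree $-\theta\alpha_i$, and $r_j(u_i)=0$ for $j\in\Ib$. Here $r_j(E_k)=\delta_{jk}$ and $r_j(ab)=\sqq^{(\alpha_j,|b|)}r_j(a)b+ar_j(b)$. By \eqref{eq:p1},
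\[
[S_j]\tr(ab)=([S_j]\tr a)\,b+\sqq^{-(\alpha_j,|a|)}a\,([S_j]\tr b).
\]
So on each homogeneous component of $\cc$, the operator $[S_j]\tr$ is a nonzero multiple of $r_j$. Lemma~\ref{lem:u} now gives
\begin{equation}\label{eq:Gu}
\G[S_i]\in\C^\times u_i^{[-1]}\qquad(i\in\Iw).
\end{equation}

Put
\[
B_i=F_i+u_iK_i'\quad(i\in\Iw),\qquad B_j=F_j\quad(j\in\Ib).
\]
Let $\Gamma$ be the group generated by $K_j,K_j'$ $(j\in\Ib)$ and $\widetilde k_i=K_iK'_{\tau i}$ $(i\in\Iw)$. It is free abelian on the elements $K_j$ $(j\in\Ib)$ and $\kappa_k=K_{-\theta\alpha_k}K_k'$ $(k\in\I)$. Let $\bA$ be the subalgebra generated by $\Gamma$ and the $E_j$ $(j\in\Ib)$. The \emph{universal $\imath$quantum group} $\tUi$ is the subalgebra generated by $\bA$ and all the $B_k$ \cite{LW1,WZ}.

\begin{lemma}\label{lem:coideal}
For $k\in\I$ we have $B_k\bA\subseteq\bA B_k+\bA$ and $\Delta(B_k)\in B_k\otimes K_k'+\bA\otimes\tU$. Moreover $\Delta(\bA)\subseteq\bA\otimes\tU$.
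\end{lemma}

\begin{proof}
Conjugation by an element of $\Gamma$ multiplies $F_i$ and $u_i$ by the same scalar. For $i\in\Iw$ and $j\in\Ib$, apply $\G$ to $S_j^{[1]}S_i^{[0]}=\sqq^{-(\alpha_i,\alpha_j)}S_i^{[0]}S_j^{[1]}$. By \eqref{eq:Gu} this gives $E_ju_i=\sqq^{-(\alpha_i,\alpha_j)}u_iE_j$, whence $[E_j,B_i]=0$. For $k\in\Ib$ we have $[E_j,B_k]\in\C\Gamma$. This proves the first claim.

Write $\Delta(u_i)=\sum u'K_{|u''|}\otimes u''$ with $u',u''\in\U^+$. For $j\in\Ib$, the operator $1\otimes r_j$ kills $\sum u'\otimes u''$. By \eqref{eq:adj}, these $r_j$ have no common kernel on $\ch_\bullet^+$. So we may assume that either $u''=1$, or $|u''|\in\alpha_{\tau i}+\N\Ib$ and $u'\in\bA$. In the latter case $K_{|u''|}K_i'\in\Gamma$. The remaining assertions are immediate.
\end{proof}

\subsection{The homomorphism $\tpsi$}

\begin{proposition}\label{prop:hom}
There are $\lambda_k\in\C^\times$, with $\lambda_k=1$ for $k\in\Ib$, and an algebra homomorphism $\tpsi:\tUi\to\iH$ such that, for $k\in\I$ and $j\in\Ib$,
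\[
B_k\mapsto[S_k],\qquad \kappa_k\mapsto\lambda_k\K_k,\qquad K_j\mapsto\LL_j,\qquad E_jK_j^{-1}\mapsto-(\sqq_j-\sqq_j^{-1})^{-2}[\Sigma^{-1}S_j].
\]
Moreover $\Delta(\Ker\tpsi)\subseteq\Ker\tpsi\otimes\tU$.
\end{proposition}

\begin{proof}
Put $\tE_k=E_kK_k^{-1}$ and $t_k=K_k'K_k^{-1}$. Note that $t_j=\kappa_j$ for $j\in\Ib$. The $\tE_k$ satisfy the Serre relations, and
\begin{equation}\label{eq:FE}
F_k\tE_l-\sqq^{-(\alpha_k,\alpha_l)}\tE_lF_k=-\delta_{kl}\,\frac{1-t_k}{\sqq_k-\sqq_k^{-1}}.
\end{equation}
Let $P$ be the monoid generated by $\Gamma$ and the $t_i$ $(i\in\Iw)$. Give $K_i'$ degree $1$ and $K_i$ degree $-1$ for white $i$, and give $K_j,K'_j$ degree $0$ for black $j$. Then $P_+=P\setminus\Gamma$ is the set of elements of $P$ of positive degree, so it is an ideal of $P$.

Let $\U'$ be the subalgebra generated by $P$ and all $\tE_k,F_k$. By the triangular decomposition, $\U'=\la\tE_k\ra\otimes\C P\otimes\U^-$. It is presented by the Serre relations, the commutation rules with $P$, and \eqref{eq:FE}. Since $u_iK_i'\in\C^\times\kappa_i\,u_i(\tE)$, it contains $\tUi$.

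For any $\lambda_k$ as in the statement, we claim that there is a homomorphism $\iota:\U'\to\T\cd$ with
\begin{gather*}
\tE_k\mapsto-(\sqq_k-\sqq_k^{-1})^{-2}S_k^{[-1]},\qquad F_k\mapsto[S_k]+b_k,\\
\kappa_k\mapsto\lambda_k\K_k,\qquad K_j\mapsto\LL_j\ \ (j\in\Ib),\qquad P_+\to0,
\end{gather*}
where $b_k=\sqq_k^{-2}\K_kS_k^{[-2]}$ for $k\in\Ib$, and $b_k=0$ for $k\in\Iw$.

The commutation rules with $P$ hold by the definition of $\wt$. The families $(S_k^{[-1]})$, $([S_k])$ and $(b_k)$ each satisfy the Serre relations. By Lemma~\ref{lem:rel}(2), $b_l[S_k]=\sqq^{(\alpha_k,\alpha_l)}[S_k]b_l$. Hence the sums $[S_k]+b_k$ satisfy the Serre relations too, being the images of the generators under Lusztig's twisted coproduct $r$ \cite[1.2.6]{Lu}. For $k\in\Ib$, \eqref{eq:SS} gives
\[
b_kS_l^{[-1]}-\sqq^{-(\alpha_k,\alpha_l)}S_l^{[-1]}b_k=-\delta_{kl}(\sqq_k-\sqq_k^{-1})\K_k.
\]
This identity and \eqref{eq:SS} show that \eqref{eq:FE} is respected. The claim follows.

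By \eqref{eq:PhiS} and Proposition~\ref{prop:G}, $\iota(B_j)=\Phi[S_j]$ for $j\in\Ib$. By \eqref{eq:PhiS} and \eqref{eq:Gu}, for $i\in\Iw$ there is a unique $\lambda_i\neq0$ with $\iota(B_i)=\Phi[S_i]$. Also $\iota(\bA)\subseteq\T\ch_\bullet^{[-1]}$. By Theorem~\ref{thm:assoc}, $\iota(\tUi)$ lies in the image of $\Phi$, and we set $\tpsi=\Phi^{-1}\iota|_{\tUi}$.

Let $g\in\Gamma$, and let $a,b$ be homogeneous noncommutative polynomials. Then $\iota\big(a(\tE)\,g\,b(F)\big)$ is a nonzero multiple of $\iota(g)\,a(S)^{[-1]}b(S)^{[0]}$, plus terms whose factor in $\ch^{[0]}$ has smaller height. By Theorem~\ref{thm:RG} and Lemma~\ref{lem:rel}(1), it follows that $\Ker\iota=P_+\U'$.

Finally, $\Delta(\tE_k)=\tE_k\otimes K_k^{-1}+1\otimes\tE_k$, so $\Delta(\U')\subseteq\U'\otimes\tU$. Hence $\Delta(\Ker\iota)\subseteq\Ker\iota\otimes\tU$. Since $\Delta(\tUi)\subseteq\tUi\otimes\tU$ by Lemma~\ref{lem:coideal}, the last assertion follows.
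\end{proof}

\subsection{$\imath$Quantum groups via $\imath$Hall algebras}
Put $\cc^\imath=\T\,\ch_\bullet^{[-1]}\,\cc\subseteq\iH$.

\begin{theorem}\label{thm:main}
For every generalized Satake diagram, $\tpsi:\tUi\to\iH$ is injective, with image $\cc^\imath$. In finite type it is an isomorphism.
\end{theorem}

\begin{proof}
Let $\tUi_n$ be the span of the products $aB_{k_1}\cdots B_{k_m}$ with $a\in\bA$ and $m\le n$. By Lemma~\ref{lem:coideal}, this is an exhaustive algebra filtration with $\Delta(\tUi_n)\subseteq\tUi_n\otimes\tU$. Let $\cc_n^\imath\subseteq\cc^\imath$ be spanned by the products whose factor in $\cc$ has height at most $n$. By Theorem~\ref{thm:RG}, $\tpsi$ maps $\bA$ isomorphically onto $\cc^\imath_0$.

By Proposition~\ref{prop:G} and \eqref{eq:Gu}, $\G[S_k]$ is a polynomial in the $S_l^{[m]}$ with $m<0$. So \eqref{eq:PhiS}, \eqref{eq:SS} and Lemma~\ref{lem:rel}(2) show that $x*[S_k]\in x[S_k]+\cc_n^\imath$ for $x\in\cc_n^\imath$. Therefore
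\begin{equation}\label{eq:lead}
\tpsi(aB_{k_1}\cdots B_{k_n})\in\tpsi(a)[S_{k_1}]\cdots[S_{k_n}]+\cc^\imath_{n-1},
\end{equation}
and $\tpsi(\tUi_n)=\cc_n^\imath$ for all $n$.

We prove by induction on $n$ that $\tpsi$ is injective on $\tUi_n$, and that $\mathsf s(B)\in\tUi_{n-1}$ for each Serre polynomial $\mathsf s$ of length $n$. The case $n=0$ is done. Let $\mathsf s$ have length $n$ and degree $\mu=(1-c_{kl})\alpha_k+\alpha_l$, where $k\neq l$.

By \eqref{eq:lead}, there is $b\in\tUi_{n-1}$ such that $y=\mathsf s(B)-b\in\Ker\tpsi$. By Lemma~\ref{lem:coideal} and Proposition~\ref{prop:hom},
\[
\Delta(y)-y\otimes K_\mu'\in(\tUi_{n-1}\cap\Ker\tpsi)\otimes\tU=0.
\]
Applying the counit to the first factor gives $\mathsf s(B)\in b+\C K'_\mu$. Now grade $\tU$ by $\Z\I/(1-\theta)\Z\I$. Each $B_m$ is homogeneous of degree $-\alpha_m$, so $\tUi_{n-1}$ is a graded subspace. If $\mu\notin(1-\theta)\Z\I$, taking components of degree $-\mu$ gives $\mathsf s(B)\in\tUi_{n-1}$.

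Suppose instead that $\mu$ is an integral combination of the $\beta_i$ in \eqref{eq:beta}. If $l$ is black, then $k=\tau k$ is white and $\mu=m\beta_k$ with $m\nu_k=\alpha_l$. Thus $m=1$, $c_{kl}=-1$ and $\nu_k=\alpha_l$, contrary to (S2). So $l$ is white. Its coefficient in $\mu$ is $1$, which forces $k=\tau l$, $c_{kl}=0$ and $\nu_k=0$. Then $k$ and $l$ have no black neighbours, so $u_k=E_l$ and $u_l=E_k$. The relations of $\tU$ give
\[
[B_k,B_l]=[F_k+E_lK_k',\,F_l+E_kK_l']=\frac{\widetilde k_l-\widetilde k_k}{\sqq_k-\sqq_k^{-1}}\in\bA.
\]
Hence $\mathsf s(B)\in\tUi_{n-1}$ in all cases.

It follows that $\tUi_n/\tUi_{n-1}$ is a quotient of $\bA\otimes\U^-_n$, where $\U^-_n$ is the part of height $n$. By \eqref{eq:lead} and Theorem~\ref{thm:RG}, the composite $\bA\otimes\U_n^-\to\cc^\imath_n/\cc^\imath_{n-1}$ is bijective. So $\tpsi$ is injective on $\tUi_n$, which completes the induction. In finite type $\cc=\ch$, and so $\cc^\imath=\iH$.
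\end{proof}

\begin{remark}
The $\T$-module $\cc^\imath$ is a direct summand of $\iH$. So $\tpsi$ remains injective, and bijective in finite type, when central elements of $\Gamma$ are specialized to scalars on both sides. This is how the algebras $\U^\imath_{\boldsymbol\varsigma}$ with parameters arise from $\tUi$ \cite{LW1,WZ}.
\end{remark}

\section{The quasi-split case}\label{sec:qs}

In this section $\Ib=\emptyset$. Thus $\theta=-\tau$, $\cn=\ch$, and $\G[Z]=(\Fo_\chi\tau[Z])^{[-1]}$. We obtain $\iH$ from the Ringel--Hall algebra of an abelian category.

\subsection{The category $\ce$}\label{subsec:E}
Let $\Omega'$ be the set of arrows $h:i\to j$ for which $Q$ orients the edge $\tau h$ as $\tau i\to\tau j$. Let $\Omega''$ be the set of the other arrows. For $h:i\to j$ in $\Omega''$, write $h^*:\tau j\to\tau i$ for the arrow on the edge $\tau h$. Then $h^*\in\Omega''$ and $h^{**}=h$; it may happen that $h^*=h$. If $e''$ is the part of $e$ contributed by $\Omega''$, then
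\begin{equation}\label{eq:e2}
e''(\tau\alpha,\tau\beta)=e''(\beta,\alpha),\qquad\la\tau\alpha,\tau\beta\ra-\la\alpha,\beta\ra=e''(\alpha,\beta)-e''(\beta,\alpha).
\end{equation}

An object of $\ce$ is a triple $X=(V,x,\ep)$. Here $(V,x)\in\rep Q$, and $\ep$ is a family of $\F_i$-linear maps $V_i\to V_{\tau i}$ with
\[
\ep^2=0,\qquad\ep x_h=x_{\tau h}\ep\quad(h\in\Omega').
\]
This is an abelian category with finite $\Hom$ and $\Ext^1$. Let $\ch(\ce)$ be its Ringel--Hall algebra, twisted by the Euler form of $Q$. Counting cocycles, its multiplication is
\begin{equation}\label{eq:circ}
[X]\circ[Y]=\sqq^{\la X,Y\ra}q^{-X\cdot Y}\sum_{(y,f)}\left[V_Y\oplus V_X,\begin{pmatrix}x_Y&y\\0&x_X\end{pmatrix},\begin{pmatrix}\ep_Y&f\\0&\ep_X\end{pmatrix}\right],
\end{equation}
summed over the pairs $(y,f)$ for which the triple lies in $\ce$.

Let $\cI\subseteq\ch(\ce)$ be the span of the elements $[V,x',\ep]-\chi(c)[V,x,\ep]$ of the following three kinds. The components of $x$ that are not mentioned are unchanged, and $\eta,\eta_h$ are arbitrary $\F_h$-linear maps for which the formulas make sense.
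\begin{enumerate}
\item[(R1)] $x_h'=x_h+\ep\eta_h+\eta_{\tau h}\ep$ for all $h\in\Omega'$, and $c=0$.
\item[(R2)] $x_h'=x_h+\ep\eta$ for one $h\in\Omega''$, and $c=\Tr(\eta\,\ep\,x_{h^*})$.
\item[(R3)] $x_h'=x_h+\eta\ep$ for one $h\in\Omega''$, and $c=\Tr(x_{h^*}\,\ep\,\eta)$.
\end{enumerate}

\begin{lemma}
The subspace $\cI$ is a two-sided ideal.
\end{lemma}

\begin{proof}
Consider a move with parameter $\eta$ on one factor of \eqref{eq:circ}, and extend $\eta$ by zero to $V_Y\oplus V_X$. The extended move preserves block triangularity. It induces the given move on one diagonal block and does not change the other. So it is a bijection between the terms of the two products. By triangularity it has the same scalar $c$ on every term.
\end{proof}

\subsection{A Hall basis}
Call $X\in\ce$ \emph{admissible} if $\im\ep$ and $\Ker\ep$ are stable under $x$. In that case $Z=\im\ep$, $H(X)=\Ker\ep/\im\ep$ and $Z'=V/\Ker\ep$ are representations of $Q$. The map $\ep$ induces linear isomorphisms $\bar\ep:Z'_i\to Z_{\tau i}$, and we put
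\[
W(X)=\sum_{h\in\Omega''}\Tr\big(x_h^Z\;\bar\ep\;x_{h^*}^{Z'}\;\bar\ep^{\,-1}\big)\in\F_q.
\]
For $\gamma\in\N\I$, let $A_\gamma$ be the object with $x=0$ and $\Ker\ep=\im\ep$ of class $\gamma$. We regard $\rep Q$ as the subcategory of $\ce$ where $\ep=0$.

\begin{lemma}\label{lem:basis}
If $X$ is not admissible, then $[X]\in\cI$. If $X$ is admissible and $\im\ep$ has class $\gamma$, then
\[
[X]\equiv\chi(W(X))\,[A_\gamma\oplus H(X)]\pmod{\cI}.
\]
The elements $[A_\gamma\oplus M]$, for $\gamma\in\N\I$ and isoclasses $[M]$ of $\rep Q$, form a basis of $\ch(\ce)/\cI$.
\end{lemma}

\begin{proof}
Arrows in $\Omega'$ always preserve $\Ker\ep$ and $\im\ep$. Suppose that $x_{h^*}$ does not preserve $\Ker\ep$. Then there is $\eta$ with $\ep\eta=0$ and $\chi(\Tr\eta\ep x_{h^*})\ne1$, so (R2) gives $[X]\in\cI$. If $x_{h^*}$ does not preserve $\im\ep$, use (R3) with $\eta\ep=0$.

Each move changes $x$ by maps that send $\Ker\ep$ into $\im\ep$. So it preserves admissibility, non-admissibility and $H(X)$. For admissible $X$, (R1) does not affect $W$. The move (R2) changes $x_h^Z$ by $\ep\eta|_Z$ and fixes $x^{Z'}$. It therefore adds to $W$ the trace of $\eta\ep x_{h^*}$ on $Z'$, which is its trace on $V$. Likewise (R3) changes only $x_h^{Z'}$, and it adds $\Tr(x_{h^*}\ep\eta)$. Hence the linear map sending an admissible $[X]$ to $\chi(W(X))[A_\gamma\oplus H(X)]$, and the other $[X]$ to $0$, kills $\cI$. This proves linear independence.

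It remains to connect an admissible $X$ to $A_\gamma\oplus H(X)$ by moves. A splitting of the flag $\im\ep\subseteq\Ker\ep\subseteq V$ realizes both objects on $(V,\ep)$. The difference $\delta$ of their structure maps sends $\Ker\ep$ into $\im\ep$. For $h\in\Omega''$, such a map $\delta_h$ has the form $\ep\eta+\eta'\ep$, so (R2) and (R3) remove it. For the arrows in $\Omega'$, write $1=\ep s+s\ep+\varpi$, where $\varpi$ projects onto the chosen complement of $\im\ep$ in $\Ker\ep$. Then $\delta_h=\ep\eta_h+\eta_{\tau h}\ep$ with $\eta_h=s\delta_h+\varpi\delta_{\tau h}s$, so (R1) removes these.
\end{proof}

\subsection{Comparison with $\iH$}
Put $m(\gamma)=\la\tau\gamma,\gamma\ra-\frac12(\tau\gamma,\gamma)-e''(\gamma,\gamma)$.

\begin{theorem}\label{thm:qs}
The linear map
\[
\pi:\ch(\ce)/\cI\longrightarrow\iH,\qquad[A_\gamma\oplus M]\mapsto\sqq^{m(\gamma)-\la\gamma-\tau\gamma,M\ra}\,\K_\gamma[M],
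\]
is an injective algebra homomorphism. It identifies $\iH$ with the localization of $\ch(\ce)/\cI$ at the elements $[A_\gamma]$.
\end{theorem}

\begin{proof}
We compute modulo $\cI$, using Lemma~\ref{lem:basis}. Suppose first that one factor in \eqref{eq:circ} is some $A_\gamma$. Then every $f$ can be removed by a change of splitting. So we may take $f=0$, provided that we replace $q^{X\cdot Y}$ by the number of graded maps $V_X\to V_Y$ commuting with $\ep$. The counts are as follows, and $W=0$ on all admissible terms.
\[
\begin{array}{c|c|c}
(X,Y)&\log_q\#\{\text{maps commuting with }\ep\}&\log_q\#\{\text{admissible }y\}\\\hline
(A_\gamma,M)&\tau\gamma\cdot M&e(\tau\gamma,M)\\
(M,A_\gamma)&M\cdot\gamma&e(M,\gamma)\\
(A_\gamma,A_\delta)&(\gamma+\tau\gamma)\cdot\delta&e(\gamma+\tau\gamma,\delta)+e''(\tau\gamma,\tau\delta)
\end{array}
\]
Indeed, in the first row $y$ must vanish on $\im\ep$, and in the second it must take values in $\im\ep$. In the third it must preserve $\im\ep$, and along $\Omega'$ its action on $V/\Ker\ep$ is determined by its action on $\im\ep$. Thus
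\begin{gather*}
[A_\gamma]\circ[M]=\sqq^{\la\gamma-\tau\gamma,M\ra}[A_\gamma\oplus M]=\sqq^{(\gamma-\tau\gamma,M)}[M]\circ[A_\gamma],\\
[A_\gamma]\circ[A_\delta]=\sqq^{\la\gamma+\tau\gamma,\tau\delta-\delta\ra+2e''(\delta,\gamma)}[A_{\gamma+\delta}]=\sqq^{m(\gamma)+m(\delta)-m(\gamma+\delta)}[A_{\gamma+\delta}],
\end{gather*}
where the last equality uses \eqref{eq:e2}. These relations agree with those of $\sqq^{m(\gamma)}\K_\gamma$ in $\iH$. It remains to prove that $\pi([M]\circ[N])=[M]*[N]$ for $M,N\in\rep Q$.

In \eqref{eq:circ} for $[M]\circ[N]$, the map $y$ is arbitrary. The admissible terms come from the families $f:M_i\to N_{\tau i}$ that commute with the arrows in $\Omega'$ and for which $K=\Ker f$ and $Z=\im f$ are subrepresentations. Let $\gamma$ be the class of $Z$, and put $C=N/Z$. The value $W_f$ of $W$ does not depend on $y$. The homology is the extension of $K$ by $C$ given by the component of $y$ in $\mathbf E(K,C)$. Summing over $y$ and comparing with \eqref{eq:hall}, we get
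\begin{equation}\label{eq:side1}
\pi([M]\circ[N])=\sum_f\chi(W_f)\,\sqq^{-\la M,N\ra+\la K,C\ra+m(\gamma)-\la\gamma-\tau\gamma,K+C\ra}\,\K_\gamma[K][C].
\end{equation}

On the other side, Lemma~\ref{lem:rel}(3) gives $\pr([M]\,a^{[-1]}b)=([M]\tl a)\,b$ for $a,b\in\ch$. So \eqref{eq:intro} becomes
\[
[M]*[N]=\sum_{Z\subseteq N}\sqq^{\frac12(\tau\gamma,\gamma)-\la\gamma,N\ra-(\gamma-\tau\gamma,M)}\,\K_\gamma\,\big([M]\tl\Fo_\chi\tau[Z]\big)\,[N/Z].
\]
Expand $\Fo_\chi\tau[Z]$ by \eqref{eq:Fourier}. A choice of $z$, together with an epimorphism from $M$ onto the resulting representation, is the same as a family $f$ as above with image $Z$. The accompanying character value is $\chi(W_f)$. Hence
\begin{equation}\label{eq:side2}
[M]*[N]=\sum_f\chi(W_f)\,\sqq^{\frac12(\tau\gamma,\gamma)-\la\gamma,N\ra-(\gamma-\tau\gamma,M)-e''(\gamma,\gamma)-\la M,\tau\gamma\ra}\,\K_\gamma[K][C].
\end{equation}
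Substitute $M=K+\tau\gamma$ and $N=C+\gamma$. The exponents in \eqref{eq:side1} and \eqref{eq:side2} both become
\[
-(\gamma,K)+\la\tau\gamma,K\ra-\la\gamma,C\ra-\tfrac12(\tau\gamma,\gamma)-e''(\gamma,\gamma).
\]
So $\pi$ is a homomorphism. By Lemma~\ref{lem:basis} it is injective, with image $\bigoplus_{\gamma\in\N\I}\K_\gamma\ch$. The last assertion follows.
\end{proof}

\begin{corollary}\label{cor:LW}
If all $d_i=1$ and $\tau$ preserves $Q$, then $\iH$ is isomorphic to the complexification of the twisted semi-derived Ringel--Hall algebra of the $\imath$quiver algebra $\Lambda^\imath$ of \cite{LW1}.
\end{corollary}

\begin{proof}
Here $\ce$ is the category of finite-dimensional $\Lambda^\imath$-modules, every object is admissible, and $W=0=m$. A module $K$ has finite projective dimension if and only if $H(K)=0$ \cite[\S3.3]{LW1}. For such $K$ the element $\pi[K]$ is invertible. Moreover, an exact sequence $0\to K\to L\to M\to0$ splits compatibly with $\ep$ and gives $H(L)\cong H(M)$. So $\pi[L]=\pi[K\oplus M]$. Hence $\pi$ induces a homomorphism from the semi-derived Hall algebra to $\iH$. It carries the Hall basis of \cite[Theorem E]{LW1} to a basis.
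\end{proof}

\begin{example}
Let $Q=(1\to2)$, and let $\tau$ exchange the two vertices. This is the smallest diagram excluded by hypothesis (b). Objects of $\ce$ carry maps $x,\ep_1:V_1\to V_2$ and $\ep_2:V_2\to V_1$, subject only to $\ep_1\ep_2=0=\ep_2\ep_1$. By \eqref{eq:PhiS} and \eqref{eq:SS},
\begin{multline*}
[S_1]*[S_1]*[S_2]-(\sqq+\sqq^{-1})[S_1]*[S_2]*[S_1]+[S_2]*[S_1]*[S_1]\\
=\sqq^{-1/2}(\sqq-\sqq^{-1})^2(\sqq+\sqq^{-1})\big(\K_1[S_1]+[S_1]\K_2\big).
\end{multline*}
This is the inhomogeneous Serre relation of the quasi-split $\imath$quantum group of type $A_2$.
\end{example}

\begin{thebibliography}{CLPRW}

\bibitem[Br]{Br} T. Bridgeland, \emph{Quantum groups via Hall algebras of complexes}, Ann. of Math. 177 (2013), 739--759.

\bibitem[CLR]{CLR} J. Chen, Y. Lin and S. Ruan, \emph{New realization of $\imath$quantum groups via $\Delta$-Hall algebras}, arXiv:2209.00205.

\bibitem[CLPRW]{CLPRW} J. Chen, M. Lu, X. Pan, S. Ruan and W. Wang, \emph{iQuantum groups and iHopf algebras I: foundation}, arXiv:2511.11291.

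\bibitem[DX]{DX} B. Deng and J. Xiao, \emph{On double Ringel--Hall algebras}, J. Algebra 251 (2002), 110--149.

\bibitem[DR]{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 173 (1976).

\bibitem[Gr]{Gr} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. 120 (1995), 361--377.

\bibitem[Ha]{Ha} D. Happel, \emph{Triangulated categories in the representation theory of finite dimensional algebras}, LMS Lecture Note Series 119, 1988.

\bibitem[KKOP]{KKOP} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Braid symmetries on bosonic extensions}, preprint, 2024.

\bibitem[Ko]{Ko} S. Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. 267 (2014), 395--469.

\bibitem[KY1]{KY1} S. Kolb and M. Yakimov, \emph{Symmetric pairs for Nichols algebras of diagonal type via star products}, Adv. Math. 365 (2020).

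\bibitem[KY2]{KY2} S. Kolb and M. Yakimov, \emph{Defining relations of quantum symmetric pair coideal subalgebras}, Forum Math. Sigma 9 (2021).

\bibitem[Le]{Le} G. Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra 220 (1999), 729--767.

\bibitem[LW1]{LW1} M. Lu and W. Wang, \emph{Hall algebras and quantum symmetric pairs I: foundations}, Proc. London Math. Soc. 124 (2022); arXiv:1901.11446.

\bibitem[LW2]{LW2} M. Lu and W. Wang, \emph{Hall algebras and quantum symmetric pairs of Kac--Moody type}, Adv. Math. 430 (2023); arXiv:2006.06904.

\bibitem[LWZ]{LWZ} M. Lu, W. Wang and W. Zhang, \emph{Braid group action and quasi-split affine $\imath$quantum groups I}, arXiv:2203.11286.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[RV]{RV} V. Regelskis and B. Vlaar, \emph{Quasitriangular coideal subalgebras of $U_q(\mathfrak g)$ in terms of generalized Satake diagrams}, Bull. London Math. Soc. 52 (2020), 693--715.

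\bibitem[Ri]{Ri} C. M. Ringel, \emph{Hall algebras and quantum groups}, Invent. Math. 101 (1990), 583--591.

\bibitem[SV1]{SV1} B. Sevenhant and M. Van den Bergh, \emph{On the double of the Hall algebra of a quiver}, J. Algebra 221 (1999), 135--160.

\bibitem[SV2]{SV2} B. Sevenhant and M. Van den Bergh, \emph{A relation between a conjecture of Kac and the structure of the Hall algebra}, J. Pure Appl. Algebra 160 (2001), 319--332.

\bibitem[To]{To} B. To\"en, \emph{Derived Hall algebras}, Duke Math. J. 135 (2006), 587--615.

\bibitem[WZ]{WZ} W. Wang and W. Zhang, \emph{An intrinsic approach to relative braid group symmetries on $\imath$quantum groups}, Proc. London Math. Soc. 127 (2023).

\bibitem[XX]{XX} J. Xiao and F. Xu, \emph{Remarks on Hall algebras of triangulated categories}, Kyoto J. Math. 55 (2015), 477--499.

\bibitem[Zh]{Zh} H. Zhang, \emph{Periodic derived Hall algebras of hereditary abelian categories}, arXiv:2303.02912.

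\end{thebibliography}

\end{document}
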